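# Maximum likelihood estimation of microergodic parameters in multivariate Gaussian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian fields observed on a bounded region are a standard model in the geosciences and in computer experiments. Only the so-called microergodic functions of the covariance parameter can be recovered from such data, and the consistency of their maximum likelihood estimators has been established model by model. We prove it for all analytic families whose spectral matrix has a power-law expansion and a nondegenerate coherence. The dimension is arbitrary, the components may have different unknown smoothness, and the data may be scattered and noisy. This includes the full multivariate Matérn model and the critical cases in which information grows only logarithmically. We also show that microergodicity alone is not enough: in a bivariate Matérn model with a spatial delay, the delay is microergodic and has no consistent estimator.

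## 1 Introduction

Gaussian random fields have been the basic model of spatial statistics since the work of Matérn and Matheron. When the sites fill a bounded region, different covariance parameters can give equivalent laws. A function of the parameter is called *microergodic* if different values of it force orthogonal laws (Stein, 1999, Chapter 6). This property is necessary for consistent estimation. Whether it is sufficient, and whether maximum likelihood then succeeds, are basic questions of fixed-domain asymptotics. Bachoc (2020) surveys the subject, and Chenavier and Robert (2025) note the lack of a general theory.

For scalar fields, the answer is known in particular models. Ying (1991) treated the exponential covariance. Zhang (2004) and Kaufman and Shaby (2013) treated Matérn fields of known smoothness in dimension at most three; for identifiability in higher dimension, see Anderes (2010) and Bolin and Kirchner (2023). Loh, Sun and Wen (2021) estimated the smoothness by quadratic variations. Its likelihood estimator was studied by Petit (2025) on the circle and by Korte-Stapff, Karvonen and Moulines (2025) on closed manifolds. Simas and Wallin (2026) develop a likelihood theory for spectral-tail parameters. The recent preprint arXiv:2612.10006 also proposes a general framework for microergodic parameters; we have not been able to compare its statements with ours.

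Environmental data usually involve several variables, and less is known in that case. The reference model is the multivariate Matérn family of Gneiting, Kleiber and Schlather (2010), to which Li and Zhang (2011) added spatial delays. Velandia et al. (2017) studied maximum likelihood for a separable bivariate exponential model on an interval. Bachoc et al. (2022) gave sufficient conditions for equivalence of laws, and Datta and Stein (2025) allowed components of different smoothness.

The present work transfers an idea of Achard and Gannaz (2016) from long memory to this problem. They renormalise each component by its own power of the scale. The wavelet covariance matrix then becomes a constant matrix, affected by a phase-shift, up to a geometrically small error. We apply this at fine scales and keep all the terms that the data can detect. The discrepancy between two models becomes a finite sum of exponentials of the scale index, which bounds the distance between the exact likelihoods from below. Analyticity makes this bound uniform and shows that overfitting costs only $\log\log n$. It follows that the maximum likelihood estimator approaches the equivalence class of the true parameter. A phase-shift proportional to the frequency destroys this structure, and we show that it can make a microergodic parameter impossible to estimate.

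Section 2 describes the models. Section 3 gives their wavelet approximation and defines the estimator. The main results are in Section 4, and Section 5 applies them to the multivariate Matérn model. The proofs are in the appendices.

## 2 The multivariate fixed-domain framework

Let $X$ be a centred stationary Gaussian field on $\mathbb R^d$ with values in $\mathbb R^p$ and covariance
$$\Gamma_\theta(x)=\mathbb E_\theta[X(y+x)X(y)^T]=\int e^{i\xi\cdot x}F_\theta(\xi)\,d\xi .$$
The parameter lies in a compact subanalytic set $\Theta\subset\mathbb R^q$, for instance a box or a compact set defined by polynomial inequalities. Let $T\subset\mathbb R^d$ be bounded and contain a closed ball $B$. We write $P_\theta$ for the law of $X$ on $T$.

The observations are
$$Y_i=X(x_i)+\varepsilon_i,\qquad x_1,\dots,x_n\in T,$$
where the sites may depend on $n$. The errors are independent $\mathcal N(0,\Omega_\theta)$ vectors, independent of $X$. Either $\Omega_\theta=0$ for all $\theta$, or $\Omega_\theta$ is positive definite for all $\theta$.

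Put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. For matrices, $\|\cdot\|$ is the Hilbert–Schmidt norm and inequalities are between quadratic forms. The positive constants $c,C$ may change from line to line. They do not depend on $n$, on the scale, or on the running parameter $\theta$. We write $\asymp$ for two-sided bounds with such constants. The assumptions are the following.

**(A1)** The maps $\theta\mapsto\Omega_\theta$ and $\theta\mapsto\Gamma_\theta(x)$, $x\in T-T$, extend holomorphically to a common complex neighbourhood of $\Theta$, with a common bound.

**(A2)** There are functions $\nu_\ell:\Theta\to[\underline\nu,\bar\nu]\subset(0,\infty)$ such that, uniformly in $\xi$,
$$F_\theta(\xi)\asymp\Lambda_\theta(\xi)^2,\qquad \Lambda_\theta(\xi)=\operatorname{diag}\big(\langle\xi\rangle^{-\nu_\ell(\theta)-d/2}\big)_{\ell\le p}.$$

**(A3)** For some $\beta>2\bar\nu+d/2$, uniformly in $\theta$ and $|\xi|\ge1$,
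$$F_\theta(\xi)=\sum_{r=1}^{r_0}G_r\big(\theta,\xi/|\xi|\big)\,|\xi|^{-d-\gamma_r(\theta)}+O(|\xi|^{-d-\beta}).$$
The exponents $\gamma_r$ are real-valued and analytic near $\Theta$. The complex matrices $G_r$ are holomorphic in $\theta$ on a neighbourhood of $\Theta$ and jointly continuous there.

The exponents may cross and the coefficients may vanish or cancel. No identifiability is assumed.

A superscript $0$ denotes true values, and a subscript $0$ stands for $\theta^0$. The equivalence class of the true parameter is
$$[\theta^0]=\{\theta\in\Theta:\ P_\theta\text{ is equivalent to }P_0,\ \Omega_\theta=\Omega_0\}.$$
No test can consistently separate two points of a class. A function on $\Theta$ is microergodic when it is constant on every class.

### 2.1 Examples of fields

**Sums of Matérn terms.** Consider finite sums
$$F_\theta(\xi)=\sum_j A_j\,(\alpha_j^2+\xi^TQ_j\xi)^{-s_j},$$
with $A_j$ real symmetric, $\alpha_j>0$, $Q_j$ positive definite and $s_j>d/2$, all analytic in $\theta$, as is $\Omega_\theta$. For complex $\theta$ near $\Theta$ we have $\operatorname{Re}(\alpha_j^2+\xi^TQ_j\xi)\ge c\langle\xi\rangle^2$, which gives (A1). The binomial expansion gives (A3). Only (A2) remains to be checked. It holds for scalar nested anisotropic models with all $A_j>0$, and for the models of Section 5.

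**Powered exponential and Cauchy covariances.** Let $\Gamma_\theta(x)=\sigma^2g((x^TQx)^\nu)$ with $0<\nu<1$, where $g(t)=e^{-t}$, or $g(t)=(1+t)^{-b}$ with $2\nu b>d$. Then (A1) holds. Expanding $g$ at zero and taking Fourier transforms of the homogeneous terms gives (A3), with $\gamma_r=2r\nu$ and $G_1>0$. These covariances are integrable scale mixtures of Gaussian kernels. Their spectral densities are therefore continuous and positive, and (A2) follows.

## 3 Wavelet approximation and likelihood estimation

This section expresses the difference between two models scale by scale. Wavelets enter only through the proofs; the estimator uses the exact likelihood.

### 3.1 The wavelet transform

Let $B'$ be the ball concentric with $B$ and of half its radius. Let $\phi\ne0$ be real, smooth, and supported in the ball of that same half radius centred at the origin. With the convention $\hat\phi(\xi)=\int\phi(y)e^{i\xi\cdot y}dy$, define $\psi_\zeta$ by
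$$\hat\psi_\zeta(\xi)=|\xi|^{2M}\hat\phi(\xi-\zeta),\qquad \zeta\in\mathbb R^d,\ |\zeta|\le1 .$$
The integer $M$ satisfies $4M\geq 2\bar\nu+d+1$ and, under (A3), $4M>d+\max(\beta,\sup_{r,\theta}\gamma_r)$. Each $\psi_\zeta$ is supported in the support of $\phi$. The modulation $\zeta$ serves to detect anisotropy and phase.

The coefficient at scale $e^{-u}$, $u\ge0$, and position $x$ is
$$W_{u,x,\zeta}=\int X(x+e^{-u}y)\,\psi_\zeta(y)\,dy\in\mathbb C^p .$$
Its covariance matrix is
$$V_\theta(u,\zeta)=\int F_\theta(\xi)\,|\hat\psi_\zeta(e^{-u}\xi)|^2\,d\xi .$$

### 3.2 Approximation of the wavelet covariance

The next statement is the fine-scale counterpart of Proposition 2 of Achard and Gannaz (2016).

**Proposition 1.** *Assume (A2). Uniformly in $\theta$, $u$ and $\zeta$,*
$$V_\theta(u,\zeta)_{\ell\ell}\asymp e^{-2\nu_\ell(\theta)u}.\tag{1}$$
*For any square-integrable random variable $g$, the function*
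$$\omega_g(u)=e^{(2\nu_\ell(\theta)+d)u}\int_{\mathbb R^d}\big|\mathbb E_\theta[W_{u,x,\zeta}(\ell)\,\bar g]\big|^2dx$$
*satisfies*
$$\sup_{u\geq0}\omega_g(u)+\int_0^\infty\omega_g(u)\,du\le C\,\mathbb E_\theta|g|^2.\tag{2}$$
*If (A3) also holds, then $V_\theta=\bar V_\theta+O(e^{-\beta u})$, where*
$$\bar V_\theta(u,\zeta)=\sum_r e^{-\gamma_r(\theta)u}\int G_r\big(\theta,\xi/|\xi|\big)\,|\xi|^{-d-\gamma_r(\theta)}\,|\hat\psi_\zeta(\xi)|^2d\xi .$$

We renormalise by $\Pi_u=\operatorname{diag}(e^{\nu^0_\ell u})$ and weight by the square root of the number of effective positions, $e^{du/2}$. This leads to
$$E(\theta,u)=\Big(e^{du/2}\,\Pi_u\big[\bar V_\theta(u,\cdot)-\bar V_0(u,\cdot)\big]\Pi_u\,,\ \ \Omega_\theta-\Omega_0\Big),\qquad J(\theta,U)=\int_0^U\|E(\theta,u)\|^2du .$$
Here $E$ takes values in the Hilbert space $L^2(\{|\zeta|\le1\};\mathbb C^{p\times p})\oplus\mathbb C^{p\times p}$. Separating the matrix entries gives
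$$E(\theta,u)=\sum_{i=1}^N a_i(\theta)\,e^{t_i(\theta)u},\tag{3}$$
where the real functions $t_i$ and $\operatorname{Re}\langle a_i,a_{i'}\rangle$ are analytic near $\Theta$. For such sums, pointwise divergence implies a uniform rate.

**Proposition 2.** *Assume (A1)–(A3). Let $\mathcal C\subset\Theta$ be compact and subanalytic, with $J(\theta,\infty)=\infty$ for all $\theta\in\mathcal C$. Then there is $c>0$ such that $\inf_{\theta\in\mathcal C}J(\theta,U)\ge U^c$ for all large $U$.*

### 3.3 Maximum likelihood estimation

Let $\Sigma_\theta$ be the covariance matrix of $Y=(Y_1,\dots,Y_n)\in\mathbb R^{np}$. The estimator $\hat\theta_n$ is any measurable global minimiser over $\Theta$ of
$$\log\det\Sigma_\theta+Y^T\Sigma_\theta^{-1}Y .$$
We measure the distance to the true model by
$$D_n(\theta)=\|\Xi_\theta-I\|,\qquad \Xi_\theta=\Sigma_0^{-1/2}\Sigma_\theta\Sigma_0^{-1/2}.$$

## 4 Main results

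We first relate $J$ to the data and to the equivalence classes. We then state the convergence results and the counterexample.

### 4.1 Condition on the sites

**Condition (S).** There is $\kappa\in(0,1]$ such that, for all large $n$, any two sites are at least $n^{-1/\kappa}$ apart and every point of $B$ is within $n^{-\kappa}$ of a site.

Grids and quasi-uniform designs satisfy (S). It also holds almost surely for independent sites whose density is bounded, and bounded away from zero on $B$.

Set
$$\eta=\frac{\kappa\min(\underline\nu,1)}4,\qquad U_n=\frac{\eta\log n}{4\bar\nu+2d}.$$

**Proposition 3.** *Under (A1)–(A3) and (S), for all large $n$ and all $\theta\in\Theta$,*
$$J(\theta,U_n)\le C\big(1+D_n(\theta)^2\big).$$

**Proposition 4.** *Assume (A1)–(A3) and put $H_\theta=\Lambda_0^{-1}(F_\theta-F_0)\Lambda_0^{-1}$. The following are equivalent:*

1. $J(\theta,\infty)<\infty$;
2. $\int\|H_\theta(\xi)\|^2d\xi<\infty$ *and* $\Omega_\theta=\Omega_0$;
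3. $\theta\in[\theta^0]$.

The implication from 2 to 3 goes back to Skorokhod and Yadrenko (1973) for scalar fields. Multivariate versions are due to Bachoc et al. (2022) and Datta and Stein (2025). We include a short proof because the same estimate is needed for Theorem 7.

### 4.2 Convergence

**Theorem 5.** *Assume (A1)–(A3) and (S). For every $\theta^0\in\Theta$ and $\epsilon>0$ there is $c>0$ such that, for all large $n$,*
$$\mathbb P_0\big(\operatorname{dist}(\hat\theta_n,[\theta^0])\ge\epsilon\big)\le\exp\big(-(\log n)^c\big).$$
*In particular, $g(\hat\theta_n)\to g(\theta^0)$ in probability for every continuous microergodic function $g$.*

The true parameter may lie on the boundary of $\Theta$, and the Fisher information may be singular. The proof rests on the following bound, which does not use (A3).

**Theorem 6.** *Assume (A1), (A2) and (S). For all large $n$ and all $R\ge1$,*
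$$\mathbb P_0\big(D_n(\hat\theta_n)\ge R\big)\le C(\log n)^{8q}e^{-cR^2}+Ce^{-n^c}.$$
*Hence $D_n(\hat\theta_n)^2=O_{\mathbb P}(\log\log n)$.*

*Remark.* A union bound over a fine grid of $\Theta$ would give $\log n$ in place of $\log\log n$. That would not suffice, since $J(\theta,U_n)$ is itself only of order $\log n$ when the leading exponent in (3) is zero.

### 4.3 A phase-shift that cannot be estimated

Let $T=[0,1]^d$ and let $v_d$ be the volume of the unit ball. Fix $\nu>0$ and $0<\rho<\min(1,v_d^{-1/2})$. Consider
$$F_\delta(\xi)=\langle\xi\rangle^{-2\nu-d}\begin{pmatrix}1&\varrho(\xi)e^{i\xi\cdot\delta}\\ \varrho(\xi)e^{-i\xi\cdot\delta}&1\end{pmatrix},\qquad\varrho(\xi)=\rho\langle\xi\rangle^{-d/2}.\tag{4}$$
The only unknown is the delay $\delta\in[1/8,1/4]^d$. This is a bivariate Matérn model with cross-smoothness $\nu+d/4$, shifted as in Li and Zhang (2011). For $d=2$ and $\nu=1/2$, it has exponential marginal covariances and a shifted Whittle cross-covariance. It satisfies (A2).

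**Theorem 7.** *In model (4) the laws $P_\delta$ are pairwise orthogonal. Nevertheless, no sequence of measurable functions of $(X(x))_{x\in T}$ converges to $\delta$ in $P_\delta$-probability for every $\delta$. Both statements also hold for the scalar field $X_1+X_2$.*

Abstract examples in which pairwise orthogonality does not allow recovery of the parameter are classical; see Mauldin, Preiss and von Weizsäcker (1983). Theorem 7 exhibits this in a standard stationary model with a finite-dimensional parameter. The likelihood ratio, as a function of $\delta$, behaves like a multiplicative chaos in its $L^2$ phase (Kahane, 1985). A related mechanism appears in the detection problems of Arias-Castro et al. (2008).

## 5 Application to the multivariate Matérn model

The full model has entries
$$F_\theta(\xi)_{\ell m}=\tau_{\ell m}(\alpha_{\ell m}^2+|\xi|^2)^{-\nu_{\ell m}-d/2},$$
with symmetric parameter arrays and $\tau_{\ell\ell},\alpha_{\ell m},\nu_{\ell m}>0$. All parameters are estimated jointly, together with the noise covariance if there is noise. Suppose that on $\Theta$ the coherence matrix $\big(F_{\ell m}/\sqrt{F_{\ell\ell}F_{mm}}\big)_{\ell,m}$ is at least $cI$ at all frequencies. Then (A2) holds with $\nu_\ell=\nu_{\ell\ell}$. Define the gaps $g_{\ell m}=2\nu_{\ell m}-\nu_{\ell\ell}-\nu_{mm}$.

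**Corollary 8.** *Assume (S) and $\tau^0_{\ell m}\ne0$. If $g^0_{\ell m}\le d/2$, the maximum likelihood estimators of $\tau_{\ell m}$ and $\nu_{\ell m}$ are consistent. If $g^0_{\ell m}\le d/2-2$, so is that of $\alpha_{\ell m}$.*

To see this, expand
$$F_\theta(\xi)_{\ell m}=\tau_{\ell m}|\xi|^{-2\nu_{\ell m}-d}\big(1-(\nu_{\ell m}+d/2)\alpha_{\ell m}^2|\xi|^{-2}+O(|\xi|^{-4})\big).$$
Changing $(\tau_{\ell m},\nu_{\ell m})$ makes $|(H_\theta)_{\ell m}|$ at least of order $|\xi|^{-g^0_{\ell m}}$ at infinity. Changing $\alpha_{\ell m}$ with this pair fixed makes it of exact order $|\xi|^{-g^0_{\ell m}-2}$. Proposition 4 and Theorem 5 then apply.

Proposition 4 also shows that both thresholds are sharp. If $g^0_{\ell m}>d/2$, changing only this entry while keeping $g_{\ell m}>d/2$ stays within $[\theta^0]$. If $g^0_{\ell m}>d/2-2$, so does changing only $\alpha_{\ell m}$.

A second consequence concerns spatial confounding. Suppose we observe $X_1$ and $X_2=bX_1+X_3$, where $(X_1,X_3)$ is bivariate Matérn as above and $\nu_{33}\le\nu_{11}<\nu_{13}$ on $\Theta$. The observed pair satisfies (A2) with exponents $(\nu_{11},\nu_{33})$, because conjugating the mixing matrix by $\Lambda_\theta$ gives a bounded unipotent matrix.

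On $[\theta^0]$ the pair $(\tau_{11},\nu_{11})$ is fixed. If $b\ne b^0$, then $(H_\theta)_{12}$ has exact order $|\xi|^{\nu^0_{33}-\nu^0_{11}}$. The maximum likelihood estimator of $b$ is therefore consistent whenever $\nu^0_{11}\le\nu^0_{33}+d/2$, equality included. Datta and Stein (2025) construct differencing estimators under the strict inequality.

## Conclusion

For analytic power-law models with nondegenerate coherence, maximum likelihood recovers every continuous microergodic parameter. For stationary Gaussian models in general, microergodicity does not guarantee the existence of a consistent estimator. The positive result does not cover coherence matrices that become singular at high frequency, or compactly supported covariances with unknown support. Limit distributions are not addressed.

## Appendix A. Proof of Propositions 1 and 2

The classical results (T1)–(T4) used below are stated in Appendix F.

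### A.1 Proof of Proposition 1

The upper bound in (1) follows from $\langle\xi\rangle\ge|\xi|$ and a change of variables. For the lower bound, restrict the integral to $|\xi|\ge e^u$ and use that $\hat\phi$ is a nonzero entire function.

For (2), project $g$ on the closed span of $X_\ell$. The spectral representation gives $\tilde g$ with $\int|\tilde g|^2\le\mathbb E_\theta|g|^2$ and
$$\mathbb E_\theta[W_{u,x,\zeta}(\ell)\bar g]=\int e^{i\xi\cdot x}\,\hat\psi_\zeta(e^{-u}\xi)\,F_\theta(\xi)_{\ell\ell}^{1/2}\,\tilde g(\xi)\,d\xi .$$
By the choice of $M$, we have $|\xi|^{-2\nu_\ell-d}|\hat\psi_\zeta(\xi)|^2\le C\min(|\xi|,|\xi|^{-1})$. Plancherel's identity and (A2) yield
$$\omega_g(u)\le C\int\min\big(e^{-u}|\xi|,\,e^{u}|\xi|^{-1}\big)\,|\tilde g(\xi)|^2d\xi .$$
The minimum is at most $1$ and its integral in $u$ is at most $2$. This proves (2).

Finally, insert (A3) into $V_\theta$. The region $|\xi|\le1$ contributes $O(e^{-4Mu})$, both for $F_\theta$ and for each power term. The remainder on $|\xi|\ge1$ contributes $O(e^{-\beta u})$. Rescaling the power terms gives $\bar V_\theta$. ∎

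### A.2 Proof of Proposition 2

**Step 1: a Turán-type inequality.** Let $y(v)=\sum_{i=1}^Nb_ie^{-\lambda_iv}$, with Hilbert space coefficients and $0\le\lambda_i\le\bar\lambda$. We claim that
$$\|y^{(j)}(v)\|\le C(N,\bar\lambda)\,(1+v)^N\,\|y\|_{L^2[0,1]},\qquad v\ge0,\ j<N.\tag{5}$$
Put $y_0=y$ and $y_j=y_{j-1}'+\lambda_jy_{j-1}$, so that $y_N=0$. Then
$$y_{j-1}(v)=e^{-\lambda_jv}y_{j-1}(0)+\int_0^ve^{-\lambda_j(v-w)}y_j(w)\,dw .$$
Downward induction bounds every $\|y_j(v)\|$ by $C(1+v)^N\max_i\|y_i(0)\|$. The derivatives of $y$ are bounded linear combinations of the $y_j$.

It remains to bound the initial values. The scalar fundamental solutions associated with the data $(y_i(0))_{i<N}$ are linearly independent on $[0,1]$ and continuous in $(\lambda_i)\in[0,\bar\lambda]^N$. Their Gram matrix is therefore uniformly positive definite. Hence $\max_i\|y_i(0)\|\le C\|y\|_{L^2[0,1]}$, and (5) follows.

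**Step 2: a subanalytic substitute for $J$.** For $I\subset\{1,\dots,N\}$, let $E_I$ be the part of (3) with $i\in I$. Say that $(\theta,I)$, with $\theta\in\mathcal C$, is $\epsilon$-admissible if
$$t_i(\theta)\le\epsilon/4\ \text{ for } i\notin I,\qquad\sum_{j<N}\|\partial_u^jE_I(\theta,0)\|^2\le\epsilon .$$
Let $m(\epsilon)$ be the smaller of $1/\epsilon$ and the infimum, over admissible pairs, of
$$\int_0^\infty\|E_{I^c}(\theta,u)\|^2e^{-\epsilon u}du=\sum_{i,i'\notin I}\frac{\operatorname{Re}\langle a_i,a_{i'}\rangle}{\epsilon-t_i-t_{i'}} .\tag{6}$$
The admissibility conditions and the right side of (6) are semialgebraic in $\epsilon$, the $t_i$ and the $\operatorname{Re}\langle a_i,a_{i'}\rangle$. Thus $m$ is globally subanalytic.

We claim that $m(\epsilon)\to\infty$ as $\epsilon\to0$. Otherwise there are $\epsilon_k\to0$, a fixed set $I$, and $\epsilon_k$-admissible pairs $(\theta_k,I)$ with $\theta_k\to\theta\in\mathcal C$ along which (6) is bounded. By continuity, the derivatives of order less than $N$ of $E_I(\theta,\cdot)$ vanish at zero. This function solves a linear differential equation of order $N$, so it vanishes identically. Fatou's lemma then gives $J(\theta,\infty)<\infty$, a contradiction.

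By (T4), there is $c_0>0$ such that $m(\epsilon)\ge\epsilon^{-c_0}$ for small $\epsilon$.

**Step 3: comparison.** Let $U$ be large and $\theta\in\mathcal C$. We may assume $J(\theta,U)\le U$. One of the $N+1$ intervals $(\sigma,4\sigma]$, with $\sigma=4^jU^{-1/2}$ and $0\le j\le N$, contains no $t_i(\theta)$. Fix it and take $I=\{i:t_i(\theta)>4\sigma\}$.

The $a_i$ are bounded, so $\|E_{I^c}(\theta,u)\|\le Ce^{\sigma u}$. Consequently,
$$\|E_I(\theta,\cdot)\|_{L^2[U-1,U]}\le\sqrt U+Ce^{\sigma U}\le Ce^{\sigma U}.$$
Apply (5) to $y(v)=e^{4\sigma v}E_I(\theta,U-v)$. For $0\le u\le U/2$ and $j<N$, this gives
$$\|\partial_u^jE_I(\theta,u)\|\le CU^Ne^{-2\sigma U}e^{\sigma U}\le CU^Ne^{-\sqrt U}.$$
Hence $(\theta,I)$ is admissible for $\epsilon=U^{-1/4}$. Splitting (6) at $U/2$,
$$U^{c_0/4}\le m(\epsilon)\le2J(\theta,U)+CU^{2N+1}e^{-2\sqrt U}+C\int_{U/2}^\infty e^{-\epsilon u/2}du\le2J(\theta,U)+1 .$$
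This proves the proposition. ∎

## Appendix B. Proof of Propositions 3 and 4

### B.1 Proof of Proposition 3

Let $(e_z)$ and $(e'_z)$ be families in a Hilbert space, indexed by a space with measure $\mu$. Suppose that $\|e'_z\|\le C$ and that the Bessel inequality $\int|\langle e_z,g\rangle|^2d\mu\le C\|g\|^2$ holds for all $g$. Then every Hilbert–Schmidt operator $\mathcal D$ satisfies
$$\int|\langle\mathcal De_z,e'_z\rangle|^2d\mu\le C\sum_i\int|\langle e_z,\mathcal D^*g_i\rangle|^2d\mu\le C\|\mathcal D\|^2,\tag{7}$$
where $(g_i)$ is an orthonormal basis.

We use (7) on the complex span of the observations in $L^2(\mathbb P_0)$, with
$$\langle\mathcal Dg,g'\rangle=\mathbb E_\theta[g\bar g']-\mathbb E_0[g\bar g'].$$
This operator has norm $\|\mathcal D\|=D_n(\theta)$.

**Discretisation.** Let $z=(u,x,\zeta)\in[0,U_n]\times B'\times\{|\zeta|\le1\}$. Define $\tilde W_z$ by replacing $X(x+e^{-u}y)$ in $W_z$ by the observation at the nearest site, with ties broken by index.

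By (A2), $\mathbb E_\theta|X(x)-X(x')|^2\le C|x-x'|^{\min(\underline\nu,1)}$. The weights $w_i$ of the observations in $\tilde W_z$ satisfy $\sum|w_i|\le C$ and $|w_i|\le C(e^un^{-\kappa})^d\le Cn^{-\kappa/2}$. The noise therefore contributes a variance at most $Cn^{-\kappa/2}$. Altogether,
$$\mathbb E_\theta|\tilde W_z-W_z|^2\le Cn^{-2\eta},\qquad\text{while}\quad e^{(2\bar\nu+d)U_n}=n^{\eta/2}.\tag{8}$$

**The wavelet part of $J$.** Take $d\mu=e^{du}\,du\,dx\,d\zeta$ and $e_z^\ell=e^{\nu_\ell^0u}\tilde W_z(\ell)$. By (1), (2) and (8), each family $(e^\ell_z)$ is bounded and satisfies the Bessel inequality. Moreover,
$$\langle\mathcal De^\ell_z,e^m_z\rangle=e^{(\nu_\ell^0+\nu_m^0)u}(\bar V_\theta-\bar V_0)(u,\zeta)_{\ell m}+O\big(e^{(2\bar\nu-\beta)u}\big)+O\big(e^{2\bar\nu U_n}n^{-\eta}\big).$$
The two errors are bounded in $L^2(\mu)$, by $\beta>2\bar\nu+d/2$ and by (8) respectively. Summing (7) over $\ell,m$ bounds the wavelet part of $J(\theta,U_n)$ by $C(1+D_n(\theta)^2)$.

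**The noise part of $J$.** For large $n$, the ball $B$ contains $\lceil U_n\rceil$ disjoint balls of radius $4n^{-\kappa}$. By (S), each contains two distinct sites. The corresponding differences $Y_i-Y_{i'}$ equal independent $\mathcal N(0,2\Omega_\theta)$ vectors, up to errors $O(n^{-\eta})$ in $L^2(\mathbb P_\theta)$. Their components form bounded Bessel families for the counting measure. Thus (7) gives
$$U_n\|\Omega_\theta-\Omega_0\|^2\le C(1+D_n(\theta)^2).\qquad∎$$

### B.2 Proof of Proposition 4

Each of the three statements requires $\Omega_\theta=\Omega_0$, so it suffices to treat the noiseless case.

**1 implies 2.** Fix $\ell,m$ and a number $\gamma\le\nu^0_\ell+\nu^0_m+d/2$. Let $g(\xi/|\xi|)$ be the total coefficient of $|\xi|^{-d-\gamma}$ in the expansion of $(F_\theta-F_0)_{\ell m}$.

In a square-integrable exponential sum, the total coefficient of each nonnegative exponent vanishes. Hence
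$$\int g(\xi/|\xi|)\,|\xi|^{4M-d-\gamma}\,|\hat\phi(\xi-\zeta)|^2d\xi=0\qquad\text{for }|\zeta|\le1 .$$
The left side is the convolution of a polynomially bounded function with a band-limited Schwartz function. It is therefore entire in $\zeta$ and vanishes everywhere.

Take $\zeta=t\omega$ with $|\omega|=1$, divide by $t^{4M-d-\gamma}$, and let $t\to\infty$. Dominated convergence gives $g(\omega)=0$. Since this holds for all such $\gamma$, we get $H_\theta=O(\langle\xi\rangle^{-d/2-\epsilon})$ for some $\epsilon>0$.

**2 implies 3.** We prove a slightly more general estimate. Let $\Gamma'$ be a stationary covariance such that
$$\Gamma'(x)-\Gamma_0(x)=\int e^{i\xi\cdot x}\Lambda_0H\Lambda_0\,d\xi\qquad\text{on }T-T,$$
with $H\in L^2$. On a finite subset of $T$, let $\lambda_i$ be the eigenvalues of $\Sigma_0^{-1}\Sigma'$. Then, with $C$ independent of the subset,
$$\sum_i(\lambda_i-1)^2\le C\int\|H\|^2 .\tag{9}$$

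For a coefficient vector $v=(v_x)$, put $\hat v(\xi)=\sum_xv_xe^{-i\xi\cdot x}$ and $h=\Lambda_0\hat v$. By (A2), $\int|h|^2\asymp v^*\Sigma_0v$. Inserting a smooth cut-off equal to one on $T$ shows that $\hat v=\hat v*w$ for a fixed Schwartz function $w$. Using $\langle\xi'\rangle\le\sqrt2\langle\xi\rangle\langle\xi-\xi'\rangle$ and the Cauchy–Schwarz inequality, we obtain
$$|h(\xi)|^2\le C\,v^*\Sigma_0v\qquad\text{for every }\xi .$$
Evaluation at $\xi$ is thus uniformly bounded. A $\Sigma_0$-orthonormal eigenbasis $v^{(i)}$ therefore satisfies $\sum_i|h^{(i)}(\xi)|^2\le C$. Also,
$$(\lambda_i-1)^2=\Big|\int h^{(i)*}Hh^{(i)}\Big|^2\le C\int\|H\|^2|h^{(i)}|^2 .$$
Summing over $i$ proves (9).

Now suppose $H_\theta\in L^2$. Then $\nu_\ell(\theta)=\nu_\ell^0$ for every $\ell$, since otherwise $|(H_\theta)_{\ell\ell}|$ would be bounded below at infinity. So $F_\theta\asymp F_0$ and the $\lambda_i$ are bounded below. Equivalence follows from (9) and (T1).

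**3 implies 1.** Choose any design satisfying (S). By (T1), $D_n(\theta)$ is bounded. Let $n\to\infty$ in Proposition 3. ∎

## Appendix C. Preliminary results

Assume (A1), (A2) and (S), and let $n$ be large. Let $L_n(\theta)$ be the likelihood ratio of $\theta$ to $\theta^0$.

**Proposition 9.** *There are deterministic sets $\Theta_n\subset\Theta$ such that $\Xi_\theta\asymp I$ on $\Theta_n$ and $\mathbb P_0(\hat\theta_n\notin\Theta_n)\le Ce^{-n^c}$.*

*Proof.* **Step 1: eigenvalue bounds.** For scalar coefficients $v$ on the sites, put $|v|_\nu^2=\int|\hat v|^2\langle\xi\rangle^{-2\nu-d}d\xi$. For $\nu\in[\underline\nu/2,\bar\nu+1]$,
$$n^{-C}|v|^2\le|v|_\nu^2\le Cn|v|^2.\tag{10}$$
The upper bound is Cauchy–Schwarz. For the lower bound, interpolate $v$ by a sum $f$ of disjoint bump functions of diameter $n^{-1/\kappa}$. Then $\|f\|_{H^{\nu+d/2}}\le n^C|v|$, and by duality
$$|v|^2=\sum_x\bar v_xf(x)\le C|v|_\nu\|f\|_{H^{\nu+d/2}} .$$
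In particular, $n^{-C}I\le\Sigma_\theta\le CnI$.

For $v\ne0$, the function $\nu\mapsto\log|v|_\nu^2$ is convex by Hölder's inequality. By (10), it is $C\log n$-Lipschitz on $[\underline\nu,\bar\nu]$. Together with (A2) and $\Omega_\theta\asymp\Omega_0$, this shows that for any fixed $C_1$ we have $\Xi_\theta\asymp I$ on
$$\Theta_n=\Big\{\theta:\ \max_\ell|\nu_\ell(\theta)-\nu^0_\ell|\le C_1/U_n\Big\}.$$

**Step 2: a test based on the scalogram.** Put $I_\ell=\int_{B'}\tilde W_{U_n,x,0}(\ell)^2dx$. Under $\mathbb P_\theta$ this is a nonnegative quadratic form in a standard Gaussian vector.

By (1) and (8), its trace is of order $e^{-2\nu_\ell(\theta)U_n}$. By (2) and (8), its operator norm is at most $Ce^{-(2\nu_\ell(\theta)+d)U_n}$. By (T2), we can fix $C_1$ so that
$$\mathcal A_\theta=\Big\{\max_\ell|\log I_\ell+2\nu_\ell(\theta)U_n|\le C_1\Big\}$$
satisfies $\mathbb P_\theta(\mathcal A_\theta^c)\le Ce^{-n^c}$ for all $\theta$.

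If $\theta\notin\Theta_n$, the events $\mathcal A_\theta$ and $\mathcal A_0$ are disjoint. Therefore
$$\mathbb P_0\big(L_n(\theta)\ge e^{-1}\big)\le\mathbb P_0(\mathcal A_0^c)+e\,\mathbb P_\theta(\mathcal A_0)\le Ce^{-n^c}.\tag{11}$$

**Step 3: a union bound.** By (A1), $\theta\mapsto\Sigma_\theta$ is $Cn$-Lipschitz. By Step 1, $\log L_n$ is then $n^C$-Lipschitz on the event $|Y|^2\le n^3$, whose complement has probability at most $Ce^{-n}$.

Choose a net of $\Theta\setminus\Theta_n$, contained in that set, with mesh $n^{-C}$ and polynomially many points. Since $L_n(\hat\theta_n)\ge1$, on this event $\hat\theta_n\notin\Theta_n$ implies $L_n\ge e^{-1}$ at some point of the net. Summing (11) concludes the proof. ∎

Put $S_\theta=\Xi_\theta^{-1}-I$ and $\mathcal S_R=\{S_\theta:\theta\in\Theta_n,\ D_n(\theta)\le2R\}$. The next bound is in the spirit of the entropy estimates of tame geometry (Yomdin and Comte, 2004). What matters is that it is polynomial in $\log n$.

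**Proposition 10.** *For $R\ge1$ and $0<\epsilon\le1$, the set $\mathcal S_R$ has an $\epsilon$-net in Hilbert–Schmidt norm with at most $(CR\epsilon^{-1}\log n)^{4q}$ points.*

*Proof.* On $\Theta_n$ we have $\|S_\theta-S_{\theta'}\|\asymp\|\Xi_\theta-\Xi_{\theta'}\|$. It suffices to bound the size of an $\epsilon$-separated family of matrices $\Xi_\theta-I$ of norm at most $2R$.

Cover $\Theta$ by a fixed finite number of small real cubes, whose concentric polydiscs of twice the radius lie in the neighbourhood of (A1). We work in one cube. On its polydisc, $\|\Xi_\theta\|\le n^C$. By Cauchy's estimates, the real part $\mathcal P$ of the Taylor polynomial of degree $k_0=\lceil C\log(n/\epsilon)\rceil$ approximates $\Xi_\theta-I$ within $\epsilon/4$ at the points of $\Theta$ in the cube.

A separated family of size $\mathcal N\ge2$ therefore gives points $y_i=\mathcal P(\theta_i)$ of norm at most $3R$ and mutual distance at least $\epsilon/2$. The angle between $(y_i,3R)$ and $(y_j,3R)$ is at least $\epsilon/(12R)$. A standard Gaussian linear form gives these two vectors opposite signs with probability equal to their angle divided by $\pi$.

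By a union bound over pairs, there are $m=q+\lceil CR\epsilon^{-1}\log\mathcal N\rceil$ linear forms that give the $\mathcal N$ vectors distinct patterns of nonzero signs. Composed with $\theta\mapsto(\mathcal P(\theta),3R)$, they are polynomials of degree at most $k_0$ in $q$ variables. By (T3),
$$\mathcal N\le(Ck_0R\epsilon^{-1}\log\mathcal N)^q .$$
Since $(\log\mathcal N)^q\le C\sqrt{\mathcal N}$, we get $\mathcal N\le(Ck_0R/\epsilon)^{2q}$. Finally, $k_0\le C\epsilon^{-1}\log n$. ∎

## Appendix D. Rate of convergence and consistency

### D.1 Proof of Theorem 6

We use the standard peeling and chaining scheme (van de Geer, 2000). Let $Z=\Sigma_0^{-1/2}Y$ and $\mathcal Q(S)=Z^TSZ-\operatorname{tr}S$. On $\Theta_n$ the spectrum of $I+S_\theta$ lies in a fixed compact subset of $(0,\infty)$. Hence, for some $c_1>0$,
$$-2\log L_n(\theta)=\mathcal Q(S_\theta)+\operatorname{tr}S_\theta-\log\det(I+S_\theta)\ge\mathcal Q(S_\theta)+c_1D_n(\theta)^2 .$$
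If $\hat\theta_n\in\Theta_n$ and $R\le D_n(\hat\theta_n)\le2R$, it follows that $\sup_{\mathcal S_R}|\mathcal Q|\ge c_1R^2$.

Let $\pi_iS$ be a nearest point to $S$ in the $2^{-i}$-net of Proposition 10. Then
$$\mathcal Q(S)=\mathcal Q(\pi_0S)+\sum_{i\ge1}\mathcal Q(\pi_iS-\pi_{i-1}S).$$
If $|\mathcal Q(S)|\ge c_1R^2$, the term at some level $i\ge0$ exceeds $c_1R^22^{-i/2}/4$ in absolute value.

At level $0$, the matrices have Hilbert–Schmidt norm at most $CR$ and operator norm at most $C$. At level $i\ge1$, both norms are at most $3\cdot2^{-i}$. By (T2), each possible term at level $i$ exceeds its threshold with probability at most $2\exp(-cR^22^{i/2})$. There are at most $(CR2^i\log n)^{8q}$ such terms. Summing over $i$,
$$\mathbb P_0\big(\hat\theta_n\in\Theta_n,\ R\le D_n(\hat\theta_n)\le2R\big)\le C(\log n)^{8q}e^{-cR^2}.$$
Sum this over $R,2R,4R,\dots$ and add the bound of Proposition 9. ∎

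### D.2 Proof of Theorem 5

Cover the compact set $\{\theta\in\Theta:\operatorname{dist}(\theta,[\theta^0])\ge\epsilon\}$ by finitely many closed balls of radius $\epsilon/2$ centred in it. Let $\mathcal C$ be the intersection of their union with $\Theta$. This set is compact, subanalytic and disjoint from $[\theta^0]$.

By Proposition 4, $J(\cdot,\infty)=\infty$ on $\mathcal C$. By Propositions 2 and 3, there is $c>0$ such that $\inf_{\mathcal C}D_n^2\ge(\log n)^c$ for large $n$. Theorem 6 with $R^2=(\log n)^c$ gives the probability bound, with a smaller $c$. The last assertion follows from the uniform continuity of $g$. ∎

## Appendix E. Proof of Theorem 7

It suffices to prove orthogonality for $X_1+X_2$ and non-estimability for the pair.

### E.1 Orthogonality

The field $X_1+X_2$ has spectral density $f_\delta(\xi)=2\langle\xi\rangle^{-2\nu-d}(1+\varrho(\xi)\cos(\xi\cdot\delta))$, which satisfies (A2). Suppose its laws under $\delta\ne\delta'$ are equivalent. By (T1), the difference of the covariance forms is given by a Hilbert–Schmidt operator $\mathcal D$ on the closed span of the field on $T$ in $L^2(P_\delta)$.

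Choose $B\subset[0,3/4]^d$, so that $B+\delta\subset T$. Let $e_{u,x}=e^{\nu u}W_{u,x,0}$ be the normalised coefficients of this field. For $x\in B'$,
$$\langle\mathcal De_{u,x+\delta},e_{u,x}\rangle=e^{2\nu u}\int e^{i\xi\cdot\delta}(f_{\delta'}-f_\delta)(\xi)\,|\hat\psi_0(e^{-u}\xi)|^2d\xi .$$
Expanding the cosines produces the phases $\delta+\delta'$, $\delta-\delta'$, $2\delta$ and $0$. The first three are nonzero. After rescaling $\xi$, the Riemann–Lebesgue lemma shows that the expression equals
$$-\rho\,e^{-du/2}\Big(\int|\xi|^{-2\nu-3d/2}|\hat\psi_0(\xi)|^2d\xi+o(1)\Big),\qquad u\to\infty .$$
Its squared modulus is not integrable against $e^{du}du\,dx$. This contradicts (7), whose hypotheses hold by (1) and (2). The two laws are therefore orthogonal.

### E.2 Reduction to a periodic field

Consider the $2\pi$-periodic Gaussian field with covariance
$$\sum_{k\in\mathbb Z^d}F_\delta(k)e^{ik\cdot x}=\sum_{m\in\mathbb Z^d}\Gamma_\delta(x+2\pi m).$$
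We show that its law on $T$ is equivalent to $P_\delta$.

Matérn functions are smooth away from the origin, with exponentially decaying derivatives. The sum over $m\ne0$ is therefore smooth on $[-2,2]^d$. On $T-T$ it agrees with the Fourier transform of a Schwartz function, so (9) applies.

To bound the eigenvalues below, take a smooth cut-off $\chi$ supported in $(-\pi,\pi)^d$ and equal to one on $T$. Expanding $\chi(x)e^{-i\xi\cdot x}$ in Fourier series gives $\hat v(\xi)=\sum_k\hat v(k)w(\xi-k)$ with $w$ Schwartz. With $h$ as in B.2, this implies
$$|h(\xi)|^2\le C\sum_k|h(k)|^2\langle\xi-k\rangle^{-d-1}.$$
Hence $\int|h|^2\le C\sum_k|h(k)|^2$, which is the required lower bound. By (T1), the two laws are equivalent for each $\delta$.

A consistent estimator in model (4) would thus be consistent for the periodic field as well.

### E.3 Non-estimability

Write the periodic field as $\sum_k\langle k\rangle^{-\nu-d/2}Z_ke^{ik\cdot x}$. The Gaussian vectors $Z_k$ are independent apart from $Z_{-k}=\bar Z_k$, and have covariance $I+A_k(\delta)$, where
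$$A_k(\delta)=\varrho(k)\begin{pmatrix}0&e^{ik\cdot\delta}\\e^{-ik\cdot\delta}&0\end{pmatrix}.$$
Let $Q_\delta$ be the law of $(Z_k)$, and let $Q_*$ be its law when all $A_k=0$. Let $L_R(\delta)$ be the likelihood ratio of $Q_\delta$ to $Q_*$ for the coordinates $|k|_\infty\le R$.

For real symmetric $A,A'$ of operator norm less than one, Gaussian integration shows that the likelihood ratios of $\mathcal N(0,I+A)$ and $\mathcal N(0,I+A')$ to $\mathcal N(0,I)$ have inner product $\det(I-AA')^{-1/2}$. In Fourier coordinates, with $t=\delta-\delta'$, this gives
$$\mathbb E_*[L_R(\delta)L_R(\delta')]=\prod_{|k|_\infty\le R}\big|1-\varrho(k)^2e^{ik\cdot t}\big|^{-1}=\exp\Big(\rho^2\sum_{|k|_\infty\le R}\langle k\rangle^{-d}\cos(k\cdot t)+O(1)\Big).$$

Let $s=|t|_\infty\in(0,1/8]$. The terms with $|k|_\infty\le1/s$ have total absolute value at most $d\,v_d\log(1/s)+C$.

For the other terms, sum by parts in a direction $j$ with $|t_j|=s$. The weights $\langle k\rangle^{-d}\mathbf 1\{1/s<|k|_\infty\le R\}$ have total variation at most $Cs$ in that direction, and $|1-e^{it_j}|\ge cs$. These terms contribute $O(1)$. Uniformly in $R$,
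$$c\,s^{\,d\,v_d\rho^2}\le\mathbb E_*[L_R(\delta)L_R(\delta')]\le C\,s^{-d\,v_d\rho^2}.\tag{12}$$

Let $K_1,K_2$ be disjoint closed cubes of positive volume in $[1/8,1/4]^d$. Put
$$\bar Q_i=\frac1{|K_i|}\int_{K_i}Q_\delta\,d\delta,\qquad M_{i,R}=\frac1{|K_i|}\int_{K_i}L_R(\delta)\,d\delta .$$
Since $v_d\rho^2<1$, the upper bound in (12) is integrable over $K_i\times K_i$. The martingales $M_{i,R}$ are therefore bounded in $L^2(Q_*)$. They converge in that space to the densities $M_i=d\bar Q_i/dQ_*$. The lower bound in (12) gives $\mathbb E_*[M_1M_2]>0$. Thus $\bar Q_1$ and $\bar Q_2$ are not orthogonal.

Suppose $\hat\delta_n$ were consistent under every $Q_\delta$. By dominated convergence, the event that $\hat\delta_n$ is closer to $K_1$ than to $K_2$ would have probability tending to one under $\bar Q_1$ and to zero under $\bar Q_2$. The two mixtures would then be orthogonal, a contradiction. ∎

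## Appendix F. Additional tools

**(T1) Feldman–Hájek theorem** (Ibragimov and Rozanov, 1978, Chapter III). Two centred Gaussian laws with nonsingular finite-dimensional covariance matrices $\Sigma,\Sigma'$ are either equivalent or orthogonal. They are equivalent if and only if the eigenvalues of $\Sigma^{-1}\Sigma'$ satisfy $\min_i\lambda_i\ge c$ and $\sum_i(\lambda_i-1)^2\le C$, uniformly over finite sets of indices. In that case the difference of the covariance forms is represented by a Hilbert–Schmidt operator on the closed linear span.

**(T2) Hanson–Wright inequality** (Rudelson and Vershynin, 2013). For a standard Gaussian vector $Z$ and a symmetric matrix $S$,
$$\mathbb P\big(|Z^TSZ-\operatorname{tr}S|\ge t\big)\le2\exp\Big(-c\min\big(t^2/\|S\|^2,\ t/\|S\|_{\rm op}\big)\Big).$$

**(T3) Sign patterns** (Warren, 1968). If $m\ge q$, then $m$ real polynomials of degree at most $k_0$ in $q$ variables realise at most $(4ek_0m/q)^q$ sign patterns in $\{-1,1\}^m$.

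**(T4) Subanalytic functions** (van den Dries, 1986). The globally subanalytic sets include the semialgebraic sets, the compact subanalytic sets, and the graphs over the latter of functions analytic in a neighbourhood. They are stable under products, Boolean operations and projections. A positive globally subanalytic function on $(0,\epsilon_0)$ is asymptotic at zero to $c\,\epsilon^r$ for some $c>0$ and rational $r$.

## References

- Achard, S., Gannaz, I. (2016). Multivariate wavelet Whittle estimation in long-range dependence. *J. Time Ser. Anal.* 37. arXiv:1412.0391.
- Anderes, E. (2010). On the consistent separation of scale and variance for Gaussian random fields. *Ann. Statist.* 38.
- Arias-Castro, E., Candès, E., Helgason, H., Zeitouni, O. (2008). Searching for a trail of evidence in a maze. *Ann. Statist.* 36.
- Bachoc, F. (2020). Asymptotic analysis of maximum likelihood estimation of covariance parameters for Gaussian processes: an introduction with proofs. arXiv:2009.07002.
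- Bachoc, F., Porcu, E., Bevilacqua, M., Furrer, R., Faouzi, T. (2022). Asymptotically equivalent prediction in multivariate geostatistics. *Bernoulli* 28.
- Bolin, D., Kirchner, K. (2023). Equivalence of measures and asymptotically optimal linear prediction for Gaussian random fields with fractional-order covariance operators. *Bernoulli* 29.
- Chenavier, N., Robert, C. Y. (2025). Asymptotic properties of maximum composite likelihood estimators for max-stable Brown–Resnick random fields over a fixed-domain. arXiv:2503.05880.
- Datta, A., Stein, M. L. (2025). Consistent infill estimability of the regression slope between Gaussian random fields under spatial confounding. Preprint.
- van den Dries, L. (1986). A generalization of the Tarski–Seidenberg theorem, and some nondefinability results. *Bull. Amer. Math. Soc.* 15.
- van de Geer, S. (2000). *Empirical Processes in M-Estimation.* Cambridge University Press.
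- Gneiting, T., Kleiber, W., Schlather, M. (2010). Matérn cross-covariance functions for multivariate random fields. *J. Amer. Statist. Assoc.* 105.
- Ibragimov, I. A., Rozanov, Y. A. (1978). *Gaussian Random Processes.* Springer.
- Kahane, J.-P. (1985). Sur le chaos multiplicatif. *Ann. Sci. Math. Québec* 9.
- Kaufman, C., Shaby, B. (2013). The role of the range parameter for estimation and prediction in geostatistics. *Biometrika* 100.
- Korte-Stapff, M., Karvonen, T., Moulines, É. (2025). Smoothness estimation for Whittle–Matérn processes on closed Riemannian manifolds. arXiv:2401.00510.
- Li, B., Zhang, H. (2011). An approach to modeling asymmetric multivariate spatial covariance structures. *J. Multivariate Anal.* 102.
- Loh, W.-L., Sun, S., Wen, J. (2021). On fixed-domain asymptotics, parameter estimation and isotropic Gaussian random fields with Matérn covariance functions. *Ann. Statist.* 49.
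- Mauldin, R. D., Preiss, D., von Weizsäcker, H. (1983). Orthogonal transition kernels. *Ann. Probab.* 11.
- Petit, S. J. (2025). An asymptotic study of the joint maximum likelihood estimation of the regularity and the amplitude parameters of a periodized Matérn model. *Electron. J. Stat.* 19.
- Rudelson, M., Vershynin, R. (2013). Hanson–Wright inequality and sub-Gaussian concentration. *Electron. Commun. Probab.* 18.
- Simas, A. B., Wallin, J. (2026). Local asymptotic normality for spectral-tail likelihoods under fixed-domain sampling. arXiv:2610.09105.
- Skorokhod, A. V., Yadrenko, M. I. (1973). On absolute continuity of measures corresponding to homogeneous Gaussian fields. *Theory Probab. Appl.* 18.
- Stein, M. L. (1999). *Interpolation of Spatial Data.* Springer.
- Velandia, D., Bachoc, F., Bevilacqua, M., Gendre, X., Loubes, J.-M. (2017). Maximum likelihood estimation for a bivariate Gaussian process under fixed domain asymptotics. *Electron. J. Stat.* 11.
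- Warren, H. E. (1968). Lower bounds for approximation by nonlinear manifolds. *Trans. Amer. Math. Soc.* 133.
- Ying, Z. (1991). Asymptotic properties of a maximum likelihood estimator with data from a Gaussian process. *J. Multivariate Anal.* 36.
- Yomdin, Y., Comte, G. (2004). *Tame Geometry with Application in Smooth Analysis.* Springer.
- Zhang, H. (2004). Inconsistent estimation and asymptotically equal interpolations in model-based geostatistics. *J. Amer. Statist. Assoc.* 99.
- *A general framework for identifiability and estimation of microergodic parameters: the Matérn model and beyond* (2026). arXiv:2612.10006.
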